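\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\eop}{\hfill$\Box$\vspace{2mm}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Involution-invariant geodesics on spheres and\\ non-contractible closed geodesics on $\R P^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every isometric involution of a Riemannian or reversible Finsler $n$-sphere, $n\ge4$, has infinitely many invariant closed geodesics, and that the reciprocals of their lengths have infinite sum. No nondegeneracy or curvature assumption is made, and the statement is false for $n=2,3$. In particular, every such metric on $\R P^n$, $n\ge 4$, has infinitely many non-contractible prime closed geodesics. The proof combines Lu's splitting lemma on the space of $H^1$-curves with a Smith inequality at large odd primes.
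\end{abstract}

\section{Introduction and results}

Let $F$ be a smooth Finsler metric on the sphere $S^n$, $n\ge4$, which is reversible, that is, $F(x,-v)=F(x,v)$. Let $A$ be an isometry of $F$ with $A^r={\rm id}$ for some integer $r\ge1$. The circle $\T=\R/r\Z$ acts by translation of the parameter on the Hilbert manifold
$$
\Lambda=\{\gamma\in W^{1,2}_{\rm loc}(\R,S^n)\,|\,\gamma(t+1)=A\gamma(t)\ \forall t\}.
$$
The energy
$$
\cL(\gamma)=\int_0^1F^2(\gamma(t),\dot\gamma(t))\,dt
$$
is $\T$-invariant, has a locally Lipschitz differential, and satisfies the Palais--Smale condition \cite{CJM}. Its critical points are the constant curves in ${\rm Fix}(A)$ and the nonconstant geodesics in $\Lambda$. The latter are closed, and we call their images \textsf{$A$-invariant geodesics}. For such an image $c$ let $\ell(c)$ be the length of the underlying prime closed geodesic. When $A$ is the antipodal map, these are the lifts of the non-contractible closed geodesics of $\R P^n$.

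The basic question is whether there are infinitely many invariant geodesics. Extending the theorem of Gromoll and Meyer \cite{GM}, Grove \cite{Gr75} proved this for involutions of closed simply connected manifolds when the Betti numbers of $\Lambda$ are unbounded. General isometries were treated in \cite{GT,Ta} and Finsler metrics by Lu \cite{Lu}. On a sphere the Betti numbers are bounded, so these theorems do not apply. For generic invariant metrics there are results of Hingston \cite{Hi} and Rademacher \cite{Ra}. On $\R P^n$ and other space forms, two non-contractible closed geodesics are known for bumpy metrics \cite{DLX,LX,LLX}; see \cite{DLW,LQ} for recent work, also in the bumpy case. For an arbitrary metric on $\R P^n$, $n\ge4$, we know of no earlier result that gives even a second one.

For $A={\rm id}$ and Riemannian $F$, infinitely many closed geodesics were recently obtained in the preprints of OpenAI \cite{OA} and of Chen, Deng and Zhang \cite{CDZ}. This gives infinitely many closed geodesics on $\R P^n$, but no control of their homotopy class. The method compares a loop with its double in homology modulo $2$, and the double of a non-contractible loop in $\R P^n$ is contractible. Our aim is to settle the question in the following two cases, using iterates of odd order instead.

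\vspace{2mm}
\noindent{\bf Case 1.} $A^2={\rm id}$.

\noindent{\bf Case 2.} $A$ belongs to a finite group of isometries acting freely on $S^n$, and is conjugate to $A^{-1}$ in that group.

\vspace{2mm}
\noindent{\bf Notation.} The \textsf{level} of $\gamma$ is $\sqrt{\cL(\gamma)}$, and $\Lambda^s=\{\cL<s^2\}$. A number $s>0$ is \textsf{regular} if it is not the level of a critical point. Homology and cohomology are singular, with coefficients in a field $\F$. For a pair of $\T$-spaces, $\Delta$ is the operator of degree $-1$ on cohomology given by pulling back under the action and integrating over $\T$. It is natural, $\Delta^2=0$, and it commutes up to sign with connecting homomorphisms. We say that $A$ is \textsf{discrete} if for every $T$ only finitely many invariant geodesics have $\ell(c)\le T$.

\subsection{The cohomology at a critical level}

Suppose that $A$ is discrete. A critical orbit $\cO=\T\cdot\gamma$ with image $c$ has level $s=q\ell(c)/r$, where $q$ is the order of its isotropy group. At most two orbits with image $c$ have the same level. Thus all nonconstant critical orbits are isolated. Their critical groups are
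$$
C^*(\cO)=H^*(\{\cL\le s^2\},\{\cL\le s^2\}\setminus\cO).
$$
If $0<a<s<b$ and $s$ is the only critical level in $[a,b]$, then inclusions of invariant subsets induce the standard isomorphism
\begin{equation}\label{e:sum}
H^*(\Lambda^b,\Lambda^a)\cong\bigoplus_{\cO\ {\rm of\ level}\ s}C^*(\cO).
\end{equation}
For small $s$ the set $\Lambda^s$ has the homology of ${\rm Fix}(A)$. See \cite{GM,Gr73}, \cite[\S I.7]{Ch} and \cite[\S6.2]{Lu}.

Although $\cL$ need not be $C^2$, Lu \cite{Lu} proved a splitting lemma for it on $\Lambda$ itself, where the circle acts, and observed that the splitting is inherited by fixed point sets. From these ideas we obtain the local input of the paper.

\begin{theorem}\label{th:local}
Let $A$ be discrete. For every invariant geodesic $c$ there are numbers $B_c,\kappa_c\ge0$ such that, for every field and every critical orbit $\cO$ with image $c$ and level $s$,
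\begin{description}
\item[(i)] $\dim C^*(\cO)\le B_c$, and $C^*(\cO)$ has Euler characteristic zero;
\item[(ii)] $C^j(\cO)=0$ unless $|j-\kappa_cs|\le3n$.
\end{description}
Moreover, in Cases 1 and 2 the following holds.
\begin{description}
\item[(iii)] Suppose that the odd prime $p$ divides the isotropy order of no orbit in (\ref{e:sum}). Then on $H^*(\Lambda^b,\Lambda^a;\F_p)$ we have $\ker\Delta={\rm im}\,\Delta$, and $\Delta$ has even rank in every degree.
\end{description}
\end{theorem}

\subsection{The cohomology of the sublevel sets}

\begin{theorem}\label{th:fill}
There are positive constants $C_0,\theta_0,\theta_1$, depending only on $F$ and $A$, with the following property. For every field there is $\theta\in[\theta_0,\theta_1]$ such that for all $j\ge 0$ and $s>0$,
\begin{description}
\item[(i)] a class in $H_j(\Lambda^s)$ which vanishes in $H_j(\Lambda)$ vanishes in $H_j(\Lambda^{s+C_0})$;
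\item[(ii)] $H_j(\Lambda^s)\to H_j(\Lambda)$ is zero if $s\le\theta j-C_0$, and onto if $s\ge\theta j+C_0$.
\end{description}
\end{theorem}

For $A={\rm id}$ and a fixed field, (ii) is the resonance theorem of Hingston and Rademacher \cite{HR}. For $A={\rm id}$, Riemannian $F$ and $\F=\F_2$, both parts are proved in \cite{CDZ}, which credits \cite{OA} for the strategy. Our proof follows that of \cite{CDZ}: it uses their square of cut parameters and their Mayer--Vietoris transfer. We give it in full because we need odd characteristic and constants independent of the field.

Put $m=n$ if $\deg A=1$, and $m=2n-1$ if $\deg A=-1$. If $\deg A=-1$ and $n$ is odd, let $I=\emptyset$. Otherwise let $I=\{1,2,3,\dots\}$ for odd $m$ and $I=\{1,3,5,\dots\}$ for even $m$. Write $d_k=k(m-1)$.

\begin{proposition}\label{prop:top}
Let $p$ be an odd prime not dividing $r$. Then $H^*(\Lambda;\F_p)$ has a basis $1,e_k,f_k$ $(k\in I)$ with
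$$
\deg e_k=d_k,\qquad \deg f_k=d_k+1,\qquad \Delta f_k=k\,e_k.
$$
\end{proposition}

Since $n\ge4$, these classes have distinct degrees and
\begin{equation}\label{e:gap}
H^{d_k+2}(\Lambda;\F_p)=0\quad\forall k\in I.
\end{equation}

Now let $A$ be discrete, let $\F=\F_p$, and let $s$ be regular. Denote by $\nu(s)$ the number of $k\in I$ for which $e_k$ is nonzero on $\Lambda^s$, and set
$$
N(s)=\dim H^*(\Lambda^s),\qquad \rho(s)=N(s)-2\nu(s).
$$
Let $I_s$ consist of those $k\in I$ which satisfy at least one of the following conditions:
\begin{description}
\item[(a)] $e_i$ and $f_i$ are nonzero on $\Lambda^s$ for all $i\in I$ with $i\le k$;
\item[(b)] $p\nmid k$ and $e_k$ is nonzero on $\Lambda^s$.
\end{description}
In case (b) the class $f_k$ is also nonzero on $\Lambda^s$, because $\Delta f_k=ke_k$. Let $V_s\subset H^*(\Lambda^s)$ be spanned by the restrictions of $1$ and of $e_k,f_k$ for $k\in I_s$. We call $s$ \textsf{plain} if
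$$
\Delta H^*(\Lambda^s)\subset V_s.
$$
Put $\iota(s)=0$ if $s$ is plain and $\iota(s)=1$ otherwise, and put $\omega(s)=\nu(s)-\#I_s\ge0$. All these functions are constant on intervals of regular values.

\begin{theorem}\label{th:smith}
Let $A$ be discrete and let $p\equiv1\pmod r$ be an odd prime. For every regular $s$ with $\Lambda^s\ne\emptyset$, the number $s/p$ is regular and
$$
\rho(s)\ge\rho(s/p)+2\iota(s)-2\omega(s).
$$
\end{theorem}

The usual Smith inequality $N(s)\ge N(s/p)$ gives nothing when $N$ grows linearly. Theorem~\ref{th:smith} removes the linear part, at the cost of an error $\omega$ whose mean value is $O(1/p)$.

\subsection{Applications}

The main result of the paper is the following.

\begin{theorem}\label{th:main}
Let $F$ be a smooth reversible Finsler metric on $S^n$, $n\ge4$, and let $A$ be an isometry as in Case 1 or Case 2. Then there are infinitely many $A$-invariant geodesics. More precisely, the sum of $1/\ell(c)$ over all of them is infinite.
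\end{theorem}

\begin{corollary}\label{cor:rp}
Every Riemannian or reversible Finsler metric on $\R P^n$, $n\ge4$, has infinitely many geometrically distinct non-contractible prime closed geodesics. The reciprocals of their lengths have infinite sum.
\end{corollary}

\begin{corollary}\label{cor:sf}
Let $M$ be the quotient of $S^n$, $n\ge4$, by a smooth free action of a finite group, with any reversible Finsler metric. Every free homotopy class of loops in $M$ that is preserved by reversal of orientation contains infinitely many geometrically distinct closed geodesics.
\end{corollary}

Here is the idea. If there are few invariant geodesics, then $\rho$ is bounded by Theorems~\ref{th:local} and~\ref{th:fill}. By Theorem~\ref{th:smith} most regular values are then plain when $p$ is large. Across a typical critical level between plain values, the Betti number of degree $d_k+1$ changes by an even number. But it has to pass from $0$ to $1$.

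Playing a Smith inequality against a bound on the lifetime of homology classes is an idea of Shelukhin \cite{Sh}. It was used for Reeb flows by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}, and for closed geodesics, at the prime $2$, in \cite{OA,CDZ}. The new steps here are Theorem~\ref{th:smith} and the parity argument of Section~\ref{sec:main}.

\subsection{Concluding remarks}

The bound $n\ge4$ in Theorem~\ref{th:main} is sharp. On the round $S^2$ the involution ${\rm diag}(-1,-1,1)$ has one invariant geodesic, and on the round $S^3$ the involution ${\rm diag}(-1,-1,1,1)$ has two. Some condition on $A$ is also needed. A rotation of the round $S^{2k-1}$ by $k$ distinct angles in $(0,\pi)$ has exactly $k$ invariant geodesics, and it may generate a finite free action.

We do not decide whether Corollary~\ref{cor:rp} holds for $\R P^2$ and $\R P^3$. In those dimensions (\ref{e:gap}) fails. For $A={\rm id}$ the theorem overlaps with \cite{OA,CDZ}; its purpose is the case $A\ne{\rm id}$.

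\vspace{2mm}
\noindent{\bf Organization of this paper.} Theorems~\ref{th:local} and~\ref{th:fill} are proved in Sections~\ref{sec:local} and~\ref{sec:fill}. Section~\ref{sec:smith} treats Proposition~\ref{prop:top} and Theorem~\ref{th:smith}. Theorem~\ref{th:main} and its corollaries are deduced in Section~\ref{sec:main}.

\section{Proof of Theorem~\ref{th:local}}\label{sec:local}

Since $A$ has finite order, it preserves some Riemannian metric. Hence \cite[Theorem~1.7]{Lu} applies, and we use it in the following form.

\begin{theorem}[Lu's splitting lemma]\label{th:lu}
Let $\cO=\T\cdot\gamma$ be an isolated nonconstant critical orbit with isotropy group $\Gamma$. There are a Hilbert space $E=E^-\oplus E^0\oplus E^+$ with an orthogonal $\Gamma$-action preserving the summands, a ball $D\subset E$ around $0$, and a $\T$-equivariant homeomorphism from $\T\times_\Gamma D$ onto a neighborhood of $\cO$, sending $[0,0]$ to $\gamma$, under which
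\begin{equation}\label{e:split}
\cL=\|v^+\|^2-\|v^-\|^2+\cL^\circ(v^0).
\end{equation}
The function $\cL^\circ$ is smooth and has an isolated critical point at $0$. The index form of $\gamma$ on $T_\gamma\Lambda$ has finite index $\dim E^-$ and nullity $\dim E^0+1$. The space $E^0$ consists of Jacobi fields along $\gamma$, on which $\Gamma$ acts by translation.
\end{theorem}

Let $s$ be the level of $\cO$ and put $D_s=D\cap\{\cL\le s^2\}$. Formula (\ref{e:split}) gives the shifting theorem \cite[(1.29)]{Lu}:
\begin{equation}\label{e:shift}
H^*(D_s,D_s\setminus0)\cong C^{*-\dim E^-}(\cL^\circ,0).
\end{equation}
By excision, $C^*(\cO)$ is the cohomology of the mapping torus $\T\times_\Gamma(D_s,D_s\setminus0)$.

\vspace{2mm}
\noindent{\bf Step 1}. \textsf{Proof of (i)}. The number $\dim C^*(\cL^\circ,0)$ is at most the number of critical points near $0$ of a small Morse perturbation of $\cL^\circ$. This bound does not depend on the field. By the Wang sequence, $C^*(\cO)$ has Euler characteristic zero and dimension at most $2\dim C^*(\cL^\circ,0)$. It remains to divide the orbits with image $c$ into finitely many classes, in each of which $C^*(\cL^\circ,0)$ is the same up to a shift of degree.

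Fix an orientation of $c$. Translation by the least period is a linear map $P$ of the $2n$-dimensional space of Jacobi fields along $c$. Let $q_1$ be a common multiple of the orders of those eigenvalues of $P$ which are roots of unity. Put $q=|\Gamma|$ and $q_0=\gcd(q,q_1)$. On $E^0$ we have $P^q={\rm id}$, and therefore $P^{q_0}={\rm id}$. So the subgroup $\Gamma'\subset\Gamma$ of order $h=q/q_0$ acts trivially on $E^0$.

The homeomorphism of Theorem~\ref{th:lu} restricts to the fixed point sets of $\Gamma'$. There (\ref{e:split}) holds with the same function $\cL^\circ$. Near $\gamma$ the set ${\rm Fix}(\Gamma')\cap\{\cL\le s^2\}$ is the product of an interval and the fixed part of $D_s$. By (\ref{e:shift}) for the fixed subspace, the local cohomology of this set at the point $\gamma$ is a shift of $C^*(\cL^\circ,0)$.

Rescale time so that the generator of $\Gamma'$ becomes translation by $1$. Then ${\rm Fix}(\Gamma')$ becomes the space of $1$-periodic curves with $x(t+h/r)=Ax(t)$. The functional $\cL$ becomes a constant multiple of their energy, and $\gamma$ becomes the $q_0$-fold cover of $c$. Thus the local cohomology depends only on $q_0$ and on $h$ modulo $r$. These take finitely many values.

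\vspace{2mm}
\noindent{\bf Step 2}. \textsf{Proof of (ii)}. For a segment $J$ running along $c$, let $i(J)$ be its Morse index with fixed endpoints. The corresponding nullity is at most $n$. Vanishing at one point is a condition of codimension $n$, so for consecutive segments
$$
i(J)+i(J')\le i(J\cup J')\le i(J)+i(J')+n.
$$
Fix an initial point on $c$. It follows that the index of $q$ full turns, in either direction, differs by at most $n$ from $q\kappa$ for some $\kappa\ge0$. We may assume that $\gamma$ starts at this point. The segment $\gamma|_{[0,r]}$ makes $q$ turns and consists of $r$ isometric copies of $J=\gamma|_{[0,1]}$. Hence $|i(J)-\kappa_cs|\le n$, where $\kappa_c=\kappa/\ell(c)$.

The fields vanishing at $t=0$ have codimension $n$ in $T_\gamma\Lambda$. Therefore
$$
i(J)\le\dim E^-,\qquad \dim E^-+\dim E^0+1\le i(J)+2n.
$$
By (\ref{e:shift}) and the Wang sequence, $C^*(\cO)$ lies in degrees between $i(J)$ and $i(J)+2n$.

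\vspace{2mm}
\noindent{\bf Step 3}. \textsf{Proof of (iii)}. If $p\nmid|\Gamma|$, the transfer gives
$$
C^*(\cO)\cong H^*(\T)\otimes H^*(D_s,D_s\setminus0)^\Gamma,
$$
and $\Delta$ acts on the first factor. So $\ker\Delta={\rm im}\,\Delta$.

In Case 1 let $B={\rm id}$. In Case 2 let $B$ be an element of the group with $BAB^{-1}=A^{-1}$. The map $(R\gamma)(t)=B\gamma(-t)$ is a homeomorphism of $\Lambda$. It preserves $\cL$ and reverses the circle action. Thus $\Delta$ has the same ranks on $C^*(\cO)$ and $C^*(R\cO)$.

Suppose that $R^k\cO=\cO$ with $k$ odd. Then $B^k\gamma(-t)=\gamma(t+t_0)$ for some $t_0$. So $B^k$ fixes $\gamma(t_0/2)$, which forces $B^k={\rm id}$. Differentiating at $t=-t_0/2$ gives $\dot\gamma(t_0/2)=0$, a contradiction. Hence $R$ permutes the orbits of level $s$ in cycles of even length, and (iii) follows from (\ref{e:sum}). \eop

\section{Proof of Theorem~\ref{th:fill}}\label{sec:fill}

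For a $W^{1,2}$ path $\gamma:[0,1]\to S^n$ put $|\gamma|=\sqrt{\cL(\gamma)}$. Let $\gamma_{[s,t]}$ be its restriction to $[s,t]$, rescaled to $[0,1]$. As in \cite{GH}, we form the product $\xi\eta$ by giving $\xi$ and $\eta$ time intervals proportional to $|\xi|$ and $|\eta|$. These operations are continuous, the product is associative, and constant paths are units. Moreover
\begin{equation}\label{e:add}
|\xi\eta|=|\xi|+|\eta|,\qquad |\gamma_{[0,t]}|+|\gamma_{[t,1]}|\le|\gamma|,
\end{equation}
the second by the Cauchy--Schwarz inequality. For $z'\ne-z$ let $\sigma(z,z')$ be the shortest round arc from $z$ to $z'$. Fix an upper bound $d$ for all $|\sigma(z,z')|$.

Let $\Omega$ be the space of loops based at a point $o$, and let $\Omega^a=\{|\gamma|<a\}$. By the Bott--Samelson theorem $H_*(\Omega)=\F[U]$. Here $U$ is represented by a fixed map $S^{n-1}\to\Omega$ whose loops sweep out $S^n$ with degree one. Let $c_k$ be the infimum of those $a$ for which $U^k$ comes from $\Omega^a$. Then $c_0=0$, $c_{i+k}\le c_i+c_k$, and $c_1$ has an upper bound independent of $\F$.

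Write $S$ and $S^a$ for the singular chain complexes of $\Omega$ and $\Omega^a$. The group $H_{k(n-1)}(\Omega)$ is one-dimensional and $U^k$ does not come from the open set $\Omega^{c_k}$. Hence there is a cocycle $T_k$ of degree $k(n-1)$ with
$$
T_k(U^k)=1,\qquad T_k|_{S^{c_k}}=0.
$$

\noindent{\bf Step 1}. \textsf{Degree zero}. A loop in $\Omega^a$ can be moved slightly so that it misses $-o$. Then $t\mapsto\gamma_{[0,t]}\,\sigma(\gamma(t),o)$ joins it to the constant loop inside $\Omega^{a+d}$.

\vspace{2mm}
\noindent{\bf Step 2}. \textsf{Cutting a loop}. Put $(S\otimes S)^c=\sum_{a+b\le c}S^a\otimes S^b$. This complex computes the homology of $\{(\xi,\eta)\,|\,|\xi|+|\eta|<c\}$. Indeed, the sets $\Omega^a\times\Omega^{c-a}$ form an open cover of that space, and the Eilenberg--Zilber maps and homotopies are natural. Note that $1\otimes T_k$ maps $(S\otimes S)^c$ into $S^{c-c_k}$.

Choose a small rotation of $S^n$ which moves $o$. Let $W\subset S^n\times S^n$ be an open tubular neighborhood of its graph, containing neither $(o,o)$ nor any antipodal pair. For a map $e:Z\to S^n\times S^n$, excision and cap product with the Thom class give a homomorphism
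$$
e_!:H_j(Z,Z')\to H_{j-n}(e^{-1}W)
$$
whenever $e(Z')$ misses $W$. It is natural in $(Z,Z')$.

Let $x\in S^a$ be a cycle. Apply $e_!$ to $x\times[0,1]$, with $e(\xi,t)=(o,\xi(t))$ or $e(\xi,t)=(\xi(t),o)$. Then push forward by
$$
(\xi,t)\mapsto(\xi',\xi'')=\bigl(\xi_{[0,t]}\,\sigma(\xi(t),o),\ \sigma(o,\xi(t))\,\xi_{[t,1]}\bigr).
$$
By (\ref{e:add}) the result is represented by a cycle $\sum x'\otimes x''\in(S\otimes S)^{a+2d}$ of degree $\deg x-(n-1)$.

For either choice of $e$, this operation acts on $H_*(\Omega)$ by
\begin{equation}\label{e:cop}
U^k\mapsto\sum_{i=0}^{k-1}\pm U^i\otimes U^{k-1-i}.
\end{equation}
For $k=1$ this says that the sweepout has degree one. In general, represent $U^k$ by the family over $(S^{n-1})^k$ which runs through $k$ loops of the sweepout in equal times. Then $e^{-1}W$ is a disjoint union of $k$ open sets, one for each of these loops, and they give the $k$ terms.

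Applying $1\otimes T_k$ to (\ref{e:cop}) for $U^{i+k+1}$ yields
$$
c_i+c_k\le c_{i+k+1}+2d\le c_{i+k}+c_1+2d.
$$
Together with subadditivity this gives a number $\theta\le c_1/(n-1)$ such that
\begin{equation}\label{e:res}
\theta k(n-1)\le c_k\le\theta k(n-1)+c_1+2d\quad\forall k.
\end{equation}
For the round metric, a geodesic loop of length $2\pi i$ has index plus nullity $2i(n-1)$. So the round sublevel set at $a$ has no homology above degree $(n-1)a/\pi$. Since $F$ dominates a multiple of the round norm, $\theta$ has a positive lower bound independent of $\F$.

\vspace{2mm}
\noindent{\bf Step 3}. \textsf{The square of cut parameters}. Let $x\in S^a$ be a cycle of degree $j\ge1$. Choose $k\ge1$ with $(k-1)(n-1)<j\le k(n-1)$. Put $b=c_k+1$ and let $y\in S^b$ represent $U^k$. On $\Omega^b\times\Omega^a\times[0,1]^2$ take $e(\eta,\xi,s,t)=(\eta(s),\xi(t))$. On $e^{-1}W$ define
$$
\Psi=\bigl(\eta_{[0,s]}\,\sigma(\eta(s),\xi(t))\,\xi_{[t,1]},\ \ \xi_{[0,t]}\,\sigma(\xi(t),\eta(s))\,\eta_{[s,1]}\bigr).
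$$
The cycle $y\times x\times\partial[0,1]^2$ is a boundary, so its image under $\Psi_*e_!$ vanishes. The corners of the square are mapped to $(o,o)\notin W$. Hence this image is a sum of four contributions. On the edges $s=0$, $s=1$, $t=0$, $t=1$ the map $\Psi$ equals, respectively,
$$
(\xi'',\xi'\eta),\qquad(\eta\xi'',\xi'),\qquad(\eta'\xi,\eta''),\qquad(\eta',\xi\eta'').
$$
Therefore, with signs depending on the degrees of the terms,
$$
\sum\pm x''\otimes x'y+\sum\pm yx''\otimes x'+\sum\pm y'x\otimes y''+\sum\pm y'\otimes xy''
$$
is a boundary in $(S\otimes S)^{a+b+2d}$.

Apply $1\otimes T_{k-1}$. The first and last sums are killed, because both $x$ and $y$ have degree larger than that of $T_{k-1}$. Thus $yx_0\pm y_0x$ is a boundary in $S^{a+b+2d-c_{k-1}}$, where
$$
x_0=\sum T_{k-1}(x')\,x''\in S^{a+2d-c_{k-1}},\qquad y_0=\sum T_{k-1}(y'')\,y'\in S^{b+2d-c_{k-1}}.
$$
By (\ref{e:cop}), $y_0$ is a $0$-chain of augmentation $\pm1$. The chain $x_0$ has degree $j-k(n-1)\le0$, so it is zero or a $0$-chain. By Step 1, $x$ is homologous in $\Omega^{a+b+3d-c_{k-1}}$ to a multiple of $y$, possibly zero. If $x$ bounds in $\Omega$, this multiple is zero. Since $b-c_{k-1}\le c_1+1$, we conclude that
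\begin{equation}\label{e:death}
\ker\bigl(H_j(\Omega^a)\to H_j(\Omega)\bigr)\ \hbox{vanishes in}\ H_j(\Omega^{a+c_1+1+3d}).
\end{equation}
For $j=0$ this follows from Step 1.

\vspace{2mm}
\noindent{\bf Step 4}. \textsf{Passing to $\Lambda$}. Say that a space $Z$, filtered by open sets $Z^a$, has property (P) if for some $C$ independent of $\F$ and all $j$,
$$
\begin{array}{ll}
H_j(Z^a)\to H_j(Z^{a+C})\ \hbox{is zero}&\hbox{for }a\le\theta j-C,\\[2pt]
H_j(Z,Z^a)\to H_j(Z,Z^{a+C})\ \hbox{is zero}&\hbox{for }a\ge\theta j+C.
\end{array}
$$
By (\ref{e:res}), (\ref{e:death}) and the exact sequence of a pair, $\Omega$ has (P). By the K\"unneth formula so has $S^{n-1}\times\Omega$. Property (P) is preserved by homotopy equivalences whose maps and homotopies raise the level by a bounded amount. It also passes from two open sets and their intersection to their union. Indeed, in the Mayer--Vietoris sequence one shift of level kills the image of a class under the connecting map, and a second shift kills the class.

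Cover $S^n$ by two open caps $Q_1,Q_2$, slightly larger than opposite hemispheres. For $z\in Q_i$ choose a path $\beta_z$ from $o$ to $z$, continuous in $z$ and of bounded level. Fix a path $\beta$ from $Ao$ to $o$. The map
$$
\gamma\mapsto\bigl(z,\ \beta_z\,\gamma|_{[0,1]}\,(A\beta_z)^{-1}\beta\bigr),\qquad z=\gamma(0),
$$
is a fiber homotopy equivalence from $\{\gamma\in\Lambda\,|\,\gamma(0)\in Q_i\}$ to $Q_i\times\Omega$. Its inverse attaches the reversed paths, and all changes of level are bounded. The same holds over $Q_1\cap Q_2\simeq S^{n-1}$. Thus $\Lambda$ has (P).

Assertion (ii) follows at once. For (i), let $x\in H_j(\Lambda^s)$ vanish in $\Lambda$. If $s\le\theta j-C$, it vanishes at level $s+C$. Otherwise put $s'=\max\{s,\theta(j+1)+C\}\le s+2C+\theta$. At level $s'$ the class $x$ is the boundary of a class in $H_{j+1}(\Lambda,\Lambda^{s'})$, so it vanishes at level $s'+C$. \eop

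\section{Proofs of Proposition~\ref{prop:top} and Theorem~\ref{th:smith}}\label{sec:smith}

\noindent{\bf Proof of Proposition~\ref{prop:top}}. Let $G=\Z/r\Z$. For a $G$-space $Y$, with generator acting by $A$, let $L(Y)$ be the $\T$-space of continuous curves with $\gamma(t+1)=A\gamma(t)$. The inclusion $\Lambda\subset L(S^n)$ is a homotopy equivalence \cite{Gr73}. For $2$-connected $Y$, evaluation at $0$ gives an exact sequence
\begin{equation}\label{e:les}
\pi_{j+1}(Y)\xrightarrow{1-A_*}\pi_{j+1}(Y)\to\pi_j(L(Y))\to\pi_j(Y)\xrightarrow{1-A_*}\pi_j(Y).
\end{equation}

Let $Y$ be a functorial localization of $S^n$ at $p$ \cite{BK}, with its induced $G$-action. By (\ref{e:les}), $L(Y)$ is the localization of the simply connected space $L(S^n)$. Let $Z={\rm Map}^G(EG,Y)$. Since $r$ is invertible in $\pi_*(Y)$, the higher cohomology of $G$ with these coefficients vanishes, and so $\pi_*(Z)=\pi_*(Y)^G$. These invariants have a complement on which $1-A_*$ is invertible. By (\ref{e:les}), the evaluation $EG\times Z\to Y$ induces a weak equivalence $L(EG)\times L(Z)\to L(Y)$. Here $L(EG)$ is contractible and $G$ acts trivially on $Z$. All these maps of curve spaces are $\T$-equivariant. Hence $\Lambda$ has the $\F_p$-cohomology of the free loop space of $Z$, with $\Delta$ multiplied by the unit $r$.

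If $\deg A=1$, then $A_*=1$ and $Z\simeq S^n_{(p)}$. If $\deg A=-1$ and $n$ is odd, then $A_*=-1$ because $Y$ is an H-space, so $Z$ is weakly contractible. If $\deg A=-1$ and $n$ is even, we use Serre's decomposition \cite{Se}
$$
\pi_j(Y)\cong\pi_{j-1}(S^{n-1})_{(p)}\oplus\pi_j(S^{2n-1})_{(p)},
$$
given by suspension and by composition with the Whitehead square of the identity. The map $A_*$ is $-1$ on the first summand and $1$ on the second. So $Z\simeq S^{2n-1}_{(p)}$.

It remains to recall the free loop space of $S^m$, $m\ge3$, from Menichi \cite{Me}. Its reduced homology over $\F_p$ has one generator in each of the degrees $k(m-1)$ and $k(m-1)+1$. Here $k\ge1$ is arbitrary for odd $m$, and odd for even $m$. The circle operator sends the first generator to $\pm k$ times the second. Dualizing and rescaling gives the basis. \eop

\noindent{\bf Proof of Theorem~\ref{th:smith}}. Write $H^*(B\T)=\F_p[u]$ and $K=\F_p[u,u^{-1}]$. Let $\Z_p\subset\T$ be the subgroup of order $p$.

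\vspace{2mm}
\noindent{\bf Step 1}. \textsf{Localization}. Since $p\equiv1\pmod r$, the map $\gamma\mapsto\gamma(p\,\cdot)$ is a homeomorphism from $\Lambda$ onto the fixed point set of $\Z_p$. It multiplies levels by $p$ and takes geodesics to geodesics. So $s/p$ is regular, and the fixed point set in $\Lambda^s$ is a copy of $\Lambda^{s/p}$.

For a $\T$-space $Y$, the Borel construction for $\Z_p$ is a circle bundle over that for $\T$. The generator $v$ of $H^1(B\Z_p)$ restricts to a generator on the fiber. By the Leray--Hirsch theorem, $H^*_{\Z_p}(Y)=H^*_\T(Y)\oplus vH^*_\T(Y)$, naturally in $Y$. If $\Z_p$ acts trivially, dividing by $v$ gives a natural isomorphism $H^*_\T(Y)\cong H^*(Y)[u]$. Restriction to the fixed point sets therefore gives a commutative square
\begin{equation}\label{e:square}
\begin{array}{ccc}
H^*_\T(\Lambda)[u^{-1}]&\longrightarrow&H^*(\Lambda)\otimes K\\
\downarrow&&\downarrow\\
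H^*_\T(\Lambda^s)[u^{-1}]&\longrightarrow&H^*(\Lambda^{s/p})\otimes K,
\end{array}
\end{equation}
whose right arrow is ordinary restriction.

The lower arrow is an isomorphism. To see this, take a large multiple $l$ of $p$ and use the usual retraction of $\Lambda^s$ onto the geodesic polygons with vertices at the times $i/l$, as in \cite[\S16]{Mi}. It is $\Z_p$-equivariant, and the polygons form an open subset of $(S^n)^l$ on which $\Z_p$ acts smoothly. For a finite-dimensional $\Z_p$-manifold, restriction to the fixed point set is an isomorphism on equivariant cohomology in all large degrees \cite{AP}.

\vspace{2mm}
\noindent{\bf Step 2}. \textsf{Minimal models}. The cohomology $H^*_\T(Y)$ is computed by the natural complex $(C^*(Y)[u],\delta+uJ)$, where $C^*(Y)$ denotes cochains and $J$ induces $\Delta$ \cite{Jo}. Homological perturbation replaces it by the minimal Hirsch--Brown model
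$$
M(Y)=(H^*(Y)[u],\partial),\qquad \partial=u\Delta+O(u^2);
$$
compare \cite{AP}. The inclusion $\Lambda^s\subset\Lambda$ is modeled by an $\F_p[u]$-linear chain map $\phi:M(\Lambda)\to M(\Lambda^s)$, which modulo $u$ is restriction. Put $M=M(\Lambda^s)$.

Let $P\subset M(\Lambda)$ be the submodule generated by $1$, by $e_k,f_k$ for $k$ satisfying (a), and by $u^{-1}\partial f_k,f_k$ for the other $k\in I_s$. It is a subcomplex. Indeed, $\partial$ expresses a generator through generators of lower degree, and $u^{-1}\partial f_k$ is closed. Modulo $u$ we have $u^{-1}\partial f_k=ke_k$. So modulo $u$ the map $\phi$ takes the generators of $P$ to a basis of $V_s$. Hence $\phi$ embeds $P$ in $M$ with a free quotient $Q$.

The coefficient of $u$ in $\partial_Q$ is the map induced by $\Delta$ on $H^*(\Lambda^s)/V_s$. Thus $\partial_Q\ne0$ if $s$ is not plain.

\vspace{2mm}
\noindent{\bf Step 3}. \textsf{Counting ranks}. Tensor $P$, $M$ and $Q$ with the graded field $K$, and take all ranks and dimensions over $K$. By Step 1,
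\begin{equation}\label{e:rank1}
N(s)-N(s/p)=2\rk\partial_M.
\end{equation}
The long exact sequence of $P\to M\to Q$ gives
\begin{equation}\label{e:rank2}
\rk\partial_M=\rk\partial_P+\rk\partial_Q+\dim\ker\bigl(H(P)\to H(M)\bigr).
\end{equation}

The degrees $d_k$, $k\in I$, have a common parity; if $I=\emptyset$, choose either parity. Let $\epsilon=1$ if this parity is even and $\epsilon=0$ if it is odd. The part of $H(P)$ of this parity has dimension $\#I_s+\epsilon-\rk\partial_P$. By (\ref{e:square}), its map to $H(M)$ factors through the right arrow of that square. In this parity the arrow has rank at most $\nu(s/p)+\epsilon$. So the kernel in (\ref{e:rank2}) has dimension at least $\#I_s-\rk\partial_P-\nu(s/p)$. Consequently
$$
\rk\partial_M\ge\iota(s)+\#I_s-\nu(s/p)=\iota(s)-\omega(s)+\nu(s)-\nu(s/p).
$$
With (\ref{e:rank1}) this is the desired inequality. \eop

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

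Suppose that $\sum1/\ell(c)<\infty$. Then $A$ is discrete, and the invariant geodesics form a finite or infinite list $c_1,c_2,\dots$. Put
$$
\tau_i=\ell(c_i)/r,\qquad\delta_K=\sum_{i>K}1/\tau_i\quad(K=0,1,2,\dots).
$$
Then $\delta_K\to0$. The levels of the orbits with image $c_i$ are multiples of $\tau_i$. We call them \textsf{$K$-tail levels} if $i>K$. The upper and lower \textsf{densities} of a set $X$ of levels are the upper and lower limits of $\#(X\cap[0,T])/T$ as $T\to\infty$. The $K$-tail levels have upper density at most $\delta_K$.

Let $p\equiv1\pmod r$ be an odd prime, to be chosen at the end. We use the field $\F_p$ and the corresponding $\theta\in[\theta_0,\theta_1]$. The other constants below do not depend on $p$.

\subsection{Basic estimates}

By Theorem~\ref{th:fill}(ii), the number of $k$ for which exactly one of $e_k,f_k$ is nonzero on $\Lambda^s$ is bounded. So $\rho(s)$ differs by at most a constant $C_1$ from the dimension of the kernel of $H_*(\Lambda^s)\to H_*(\Lambda)$. By Theorem~\ref{th:fill}(i) and (\ref{e:sum}), that dimension is at most the sum of $\dim C^*(\cO)$ over the orbits with level in $[s,s+C_0]$. Theorem~\ref{th:local}(i) now gives constants $M_K>0$ such that, for regular $s$,
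\begin{equation}\label{e:rho}
\begin{array}{ll}
\rho(s)\ge-C_1&\hbox{always},\\[2pt]
\rho(s)\le M_K&\hbox{if $[s,s+C_0]$ contains no $K$-tail level}.
\end{array}
\end{equation}

An index $k$ counted by $\omega(s)$ is divisible by $p$. By Theorem~\ref{th:fill}(ii) it satisfies $\theta d_k-C_0<s<\theta(d_k+1)+C_0$. Hence there is a constant $C_2$ with
\begin{equation}\label{e:omega}
\limsup_{T\to\infty}\frac1T\int_0^T\omega(s)\,ds\le\frac{C_2}p.
\end{equation}
Note also that $\Lambda^s\ne\emptyset$ for $s\ge C_0$.

\subsection{The parity obstruction}

Call a critical level $s>C_0$ \textsf{ordinary} if $p$ divides no isotropy order at this level and the regular values immediately below and above $s$ are plain. Otherwise call it \textsf{exceptional}.

\begin{lemma}\label{lem:parity}
Let $s$ be ordinary, and let $a<s<b$ be sufficiently close to $s$. Let $B^*$ and $D^*$ be the kernel and cokernel of $H^*(\Lambda^b)\to H^*(\Lambda^a)$.
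\begin{description}
\item[(i)] If $j=d_k+1$ with $k\in I$ and $p\nmid k$, then $\dim B^j$ and $\dim D^j$ are even.
\item[(ii)] If $I=\emptyset$, then for every integer $j$ we have $\dim B^{j+2}=\dim D^j$, and this number is even.
\end{description}
\end{lemma}

\noindent{\bf Proof}. Put $R^*=H^*(\Lambda^b,\Lambda^a)$. The exact sequences
$$
0\to D^{i-1}\to R^i\to B^i\to0
$$
are compatible with $\Delta$. Let $w_i=\dim\Delta R^{i+1}$ and $z_i=\dim\Delta B^{i+1}$. By Theorem~\ref{th:local}(iii), each $w_i$ is even and $\dim R^i=w_i+w_{i-1}$.

Since $a$ is plain and $V_a$ comes from $H^*(\Lambda)$, the operator $\Delta$ vanishes on $D^*$. So $D^{i-1}$ lies in $R^i\cap\ker\Delta=\Delta R^{i+1}$. This space maps onto $\Delta B^{i+1}$ with kernel $D^{i-1}$. Thus $w_i=\dim D^{i-1}+z_i$, and we obtain
\begin{equation}\label{e:BD}
\dim D^j=w_{j+1}-z_{j+1},\qquad\dim B^j=w_{j-1}+z_j.
\end{equation}

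Since $b$ is plain, $\Delta B^*\subset V_b\cap\ker\Delta$. In (i), the part of $V_b$ of degree $j+1$ is zero by (\ref{e:gap}). The part of degree $j$ is zero unless $k\in I_b$. In that case it is spanned by $f_k$, and $\Delta f_k=ke_k$ is nonzero on $\Lambda^b$. So $z_j=z_{j+1}=0$. In (ii), $V_b$ is spanned by $1$, which does not lie in $B^*$. So all $z_i$ vanish. Both assertions follow from (\ref{e:BD}). \eop

\begin{lemma}\label{lem:dense}
The exceptional levels have lower density at least a constant $\beta_0>0$ independent of $p$.
\end{lemma}

\noindent{\bf Proof}. \textsf{The case $I\ne\emptyset$}. Put $L=C_0+(3n+1)\theta_1+1$. For large $k\in I$ with $p\nmid k$, let $j=d_k+1$ and choose regular values
$$
s_-\in(\theta j-L-1,\theta j-L),\qquad s_+\in(\theta j+L,\theta j+L+1).
$$
Discard $k$ if one of the maps $H_j(\Lambda^{s_\pm})\to H_j(\Lambda)$ is not injective. We claim that only $o(T)$ indices with $\theta j\le T$ are discarded.

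If $k$ is discarded, Theorem~\ref{th:fill}(i) gives an orbit $\cO$ with $C^{j+1}(\cO)\ne0$ at a level $s\in[s_\pm,s_\pm+C_0]$. Let $c_i$ be its image. By the choice of $L$ and Theorem~\ref{th:local}(ii),
$$
3n\theta<|s-\theta(j+1)|\le2L,\qquad|j+1-\kappa_{c_i}s|\le3n.
$$
If $\kappa_{c_i}=1/\theta$, these inequalities are incompatible. If $\kappa_{c_i}\ne1/\theta$, they bound $s$. So each $c_i$ accounts for only finitely many discarded indices. Also, a single level accounts for at most $4L/\theta_0+1$ of them. Hence for every $K$ the number in question is at most $(4L/\theta_0+1)\delta_KT+O(1)$. This proves the claim.

If $k$ is not discarded, Theorem~\ref{th:fill}(ii) gives
$$
\dim H^j(\Lambda^{s_-})=0,\qquad\dim H^j(\Lambda^{s_+})=1.
$$
By Lemma~\ref{lem:parity}(i) there is an exceptional level between $s_-$ and $s_+$. A level arises in this way from at most $(2L+2)/\theta_0+1$ indices. The indices $k\in I$ with $p\nmid k$ and $\theta j\le T$ number at least $T/(3m\theta_1)-O(1)$. The assertion follows.

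\vspace{2mm}
\noindent\textsf{The case $I=\emptyset$}. Here $\rho=N$ and $\omega=0$. Since $n$ is odd and $\deg A=-1$, the Lefschetz formula for a periodic map gives $\chi({\rm Fix}(A))=2$. By Theorem~\ref{th:local}(i), $\chi(\Lambda^s)=2$ for every regular $s$. In particular $\Lambda^s\ne\emptyset$, and Theorem~\ref{th:smith} gives $N(s/p)\le N(s)$.

Fix $K$ with $C_0\delta_K<1$. We first show that $N(s)\le M_K$ for all regular $s$. Choose $\eta>0$ such that $[s,(1+\eta)s]$ consists of regular values, and let $T=p^is$ with $i$ large. Convergence of $\sum1/\tau_l$ implies $\#\{l\,|\,\tau_l\le T\}=o(T)$. So $[T,(1+\eta)T+C_0]$ contains at most $\delta_K\eta T+o(T)$ $K$-tail levels. Hence there is a regular $s'\in[T,(1+\eta)T]$ such that $[s',s'+C_0]$ contains none of them. By (\ref{e:rho}),
$$
N(s)=N(s'/p^i)\le N(s')\le M_K.
$$

Now consider an interval in $(C_0,\infty)$ without exceptional levels. The reduced Euler characteristic is $1$, so some reduced Betti number, say in degree $j$, is odd at one regular value of the interval. By Lemma~\ref{lem:parity}(ii) it is odd at all of them. Since $\Lambda$ is $\F_p$-acyclic, Theorem~\ref{th:fill}(i) shows that every subinterval of length $C_0+1$ contains a level with $D^j\ne0$ in its interior.

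By Lemma~\ref{lem:parity}(ii) again, the sum $\sum_{i\ge0}\dim H^{j-2i}(\Lambda^s)$ decreases by $\dim D^j$ at each critical level of the interval. This sum lies between $0$ and $M_K$. So the interval has length at most $(M_K+1)(C_0+1)$, and the assertion follows. \eop

\begin{lemma}\label{lem:mean}
There is a constant $\beta>0$ such that, for all sufficiently large $p$,
$$
\liminf_{T\to\infty}\frac1T\int_0^T\iota(s)\,ds\ge\beta.
$$
\end{lemma}

\noindent{\bf Proof}. Call a critical level \textsf{$\varepsilon$-crowded} if a different critical level lies at distance less than $\varepsilon$. The upper density of these levels tends to $0$ with $\varepsilon$. Indeed, fix $K$. The $K$-tail levels and their two neighbors have upper density at most $3\delta_K$. Let $i,l\le K$. If $\tau_i/\tau_l$ is rational, distinct elements of $\tau_i\Z\cup\tau_l\Z$ are a definite distance apart. If it is irrational and $\varepsilon$ is small, equidistribution shows that the multiples of $\tau_i$ within $\varepsilon$ of $\tau_l\Z$ have density $2\varepsilon/(\tau_i\tau_l)$. Now let $\varepsilon\to0$ and then $K\to\infty$.

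Fix $\varepsilon$, independent of $p$, so that the crowded levels have upper density less than $\beta_0/4$. The levels at which some isotropy order is divisible by $p$ have upper density at most $\delta_0/p$. For large $p$ this is also less than $\beta_0/4$. By Lemma~\ref{lem:dense}, the remaining exceptional levels have lower density at least $\beta_0/2$. For each such level $s$ we have $\iota=1$ on $(s-\varepsilon/2,s)$ or on $(s,s+\varepsilon/2)$. These intervals are disjoint, so $\beta=\varepsilon\beta_0/4$ will do. \eop

\subsection{Completing the proof}

By Dirichlet's theorem we may fix an odd prime $p\equiv1\pmod r$ so large that Lemma~\ref{lem:mean} holds and $C_2/p<\beta/3$. Fix $K$ with $C_0\delta_K<\beta/3$. For an integer $h\ge1$ and regular $s\ge p^hC_0$ put
$$
\Sigma_h(s)=\sum_{i=0}^{h-1}\bigl(\iota(s/p^i)-\omega(s/p^i)\bigr).
$$
Rescaling the variable does not change upper or lower mean values. By Lemma~\ref{lem:mean} and (\ref{e:omega}), the lower mean value of $\Sigma_h$ is at least $2h\beta/3$.

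On the other hand, $\Sigma_h\le h$ everywhere, and Theorem~\ref{th:smith} gives
$$
2\Sigma_h(s)\le\rho(s)-\rho(s/p^h).
$$
By (\ref{e:rho}) the right side is at most $M_K+C_1$, except on a set whose measure in $[0,T]$ is at most $C_0\delta_K(T+C_0)$. Comparing mean values, we get
$$
\frac{2h\beta}3\le\frac{M_K+C_1}2+\frac{h\beta}3.
$$
This is false for large $h$. Theorem~\ref{th:main} is proved. \eop

\noindent{\bf Proofs of Corollaries~\ref{cor:rp} and~\ref{cor:sf}}. Let $M=S^n/G$ and lift the metric to $S^n$. A free homotopy class preserved by reversal corresponds to the conjugacy class of an element $A\in G$ as in Case 2. If $\gamma\in\Lambda$ is a nonconstant geodesic, then $\gamma|_{[0,1]}$ projects to a closed geodesic in this class. At most $|G|$ invariant geodesics have the same projected image, and projection does not increase the prime length. By Theorem~\ref{th:main}, the reciprocals of the prime lengths of the projected images have infinite sum. This proves Corollary~\ref{cor:sf}. On $\R P^n$, the prime closed geodesic underlying a non-contractible one is itself non-contractible, which gives Corollary~\ref{cor:rp}. \eop

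\end{document}
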